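\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\mD}{\mathcal{D}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mW}{\mathcal{W}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumptions}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

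\begin{document}
\title[Uniform rates for Langevin dynamics with Coulomb interactions]{Ergodicity of Langevin dynamics with Coulomb interactions at a rate independent of the number of particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the second order Langevin dynamics of $N$ confined particles in $\R^d$, $d\geq2$, with mean-field Coulomb repulsion. At every temperature, we prove exponential convergence to equilibrium at a rate $c\min(\gamma,\gamma^{-1})$, where $\gamma$ is the friction and $c$ does not depend on $N$. This holds in $L^2$, for all observables and with a universal prefactor, and also in weighted total variation. The confinement need not be convex; for $d\geq4$ its Hessian is assumed bounded. The proof integrates out the particles that are already in equilibrium and shows that the remaining ones disperse.
\end{abstract}
\maketitle

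\section{Introduction}
\subsection{Model description}
Let $N$ particles in $\R^d$, $d\geq 2$, have positions $q=(q_1,\dots,q_N)$ and momenta $p=(p_1,\dots,p_N)$ solving
\begin{equation}\label{eq:LG}
dq=p\,dt,\qquad dp=-\gamma p\,dt-\nabla U(q)\,dt+\sqrt{2\gamma\beta^{-1}}\,d\mathbf B.
\end{equation}
Here $\mathbf B$ is a Brownian motion, $\gamma,\beta>0$, and
\[
U(q)=\sum_jV(q_j)+\frac1N\sum_{j<l}K(q_j-q_l),\qquad
K(x)=\begin{cases}-\log|x|,&d=2,\\ |x|^{2-d},&d\geq3.\end{cases}
\]
The equilibrium is the Gibbs measure $\pi\propto e^{-\beta H}$, with $H=|p|^2/2+U$. Lu and Mattingly \cite{LM} proved that, for each $N$, the law of \eqref{eq:LG} converges exponentially to $\pi$ in a weighted total variation distance. Their rate comes from an implicit minorization constant, and they asked how it depends on $N$. We show that it can be taken independent of $N$.

\subsection{Connected problems}
For the overdamped dynamics, the same question asks for a uniform Poincar\'e inequality. Becker and Menegaki \cite{BM} proved one for quadratic $V$ and weak coupling. Guillin, Liu, Nectoux and Wu \cite{GLNW} treated the torus under a smallness condition. Rosenzweig \cite{R} proved a uniform logarithmic Sobolev inequality for $d=2$, quadratic $V$ and all $\beta$, and announced a Poincar\'e inequality for $d\geq3$ with Delgadino and Gvalani. Such inequalities do not by themselves give a rate for \eqref{eq:LG}, because the standard hypocoercive arguments also need control of $\nabla^2U$.

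\subsection{Discussion on rates for the Langevin equation}
For regular interactions, rates uniform in $N$ were obtained in \cite{GLWZ,GM}. For singular potentials, Baudoin, Gordina and Herzog \cite{BGH} found a rate $c/\max(\rho,N^m)$ for some $m\geq1$, where $\rho$ is a local Poincar\'e constant. Camrud, Herzog, Stoltz and Gordina \cite{CHSG} found the $L^2$ rate $c_N\min(\gamma,\gamma^{-1})$; see also \cite{CGP}. They assume $|\nabla^2U|\leq\eta|\nabla U|^2+C_\eta$ for all $\eta>0$. This fails when $d=2$, and when $d\geq3$ the constant $C_\eta$ diverges with $N$.

The main danger is a small cluster of particles that stays bound for a long time. Virial identities, such as the one behind the Lyapunov function of \cite{LM}, control only the typical particle, so they cannot detect a few exceptional ones. We therefore decompose a slowly relaxing state according to the set $B$ of particles that are out of equilibrium, and integrate out the others. In the subsystem $B$ the exceptional particles are typical, and virial identities apply.

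The decomposition is an analogue, for a non-product measure, of the excitation map of Lewin, Nam, Serfaty and Solovej \cite{LNSS}. We also use the multiplier of Dolbeault, Mouhot and Schmeiser \cite{DMS}, Serre's idea of testing a positive stress against a Brenier potential \cite{S}, Oppenheim's trickle-down argument \cite{O}, and the induction of \cite{CCL,AL}. Positive definiteness was used for uniform inequalities with regular kernels in \cite{Wa}.

\subsection{Plan of the paper}
Section \ref{sec:main} states the results, and Section \ref{sec:eq} collects estimates for resampling one particle. Section \ref{sec:typ} proves that the typical particle of a subsystem lies in no cluster. Section \ref{sec:tag} transfers this to the particles that are out of equilibrium. The main results are proved in Section \ref{sec:proof}, and Section \ref{sec:out} lists what remains open.

\section{Set-up and main results}\label{sec:main}
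\begin{assumption}\label{ass}
(i) $V$ is smooth and nonnegative. There are $c_1,c_2,c_3,M_0>0$, and for each $\eta>0$ there is $M_\eta$, such that
\[
V\geq c_1|x|^2-M_0,\quad c_2V-M_0\leq x\cdot\nabla V\leq c_3V+M_0,\quad|\nabla V|\leq\eta V+M_\eta.
\]
(ii) If $d\geq4$, then $\nabla^2V$ is bounded.
\end{assumption}

Part (i) is the hypothesis of \cite{LM}, for smooth $V$. Let $\mD$ be the set of collision-free positions and $\X=\mD\times\R^{dN}$. We quote the following facts from \cite{LM}. The sublevel sets of $H$ are compact in $\X$. Equation \eqref{eq:LG} defines a Markov semigroup $P_t$ on $\X$ that preserves $\pi$ and has a continuous transition density. We write $\mL$ for its generator.

\begin{thm}\label{thm:L2}
Let $d\geq2$ and $\beta>0$, and let Assumptions \ref{ass} hold. There is $c=c(d,\beta,V)>0$ such that for all $N\geq2$, $\gamma>0$, $t\geq0$ and $f\in L^2(\pi)$,
\[
\|P_tf-\pi f\|_{L^2(\pi)}\leq5e^{-\lambda t}\|f-\pi f\|_{L^2(\pi)},\qquad\lambda=c\min(\gamma,\gamma^{-1}).
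\]
\end{thm}

For a weight $W>0$, set $|\varphi|_W=\sup|\varphi|/(1+W)$ and $\rho_W(\nu_1,\nu_2)=\sup_{|\varphi|_W\leq1}|\nu_1\varphi-\nu_2\varphi|$.

\begin{thm}\label{thm:TV}
In the setting of Theorem \ref{thm:L2}, let $W\in C^2(\X)$ be positive, with $W\to\infty$ and $\mL W/W\to-\infty$ as $H\to\infty$. There is $C_*$, which may depend on $N$, $\gamma$ and $W$, such that
\[
\rho_W(\nu P_t,\pi)\leq C_*e^{-\lambda t}\rho_W(\nu,\pi)
\]
for all $t\geq 0$ and every probability measure $\nu$ with $\nu W<\infty$. The rate $\lambda$ is that of Theorem \ref{thm:L2}.
\end{thm}

\begin{rem}
The Lyapunov functions constructed in \cite[Section 4]{LM} satisfy the hypothesis on $W$. Thus the main theorem of \cite{LM} holds with a rate independent of $N$. The order of $\lambda$ in $N$ and $\gamma$ is optimal. Indeed, for $V=|x|^2/2$ the center of mass is a damped oscillator whose rate is at most $\min(\gamma/2,2/\gamma)$.
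\end{rem}

We replace $(p,t,V,\gamma)$ by $(\sqrt\beta p,t/\sqrt\beta,\beta V,\sqrt\beta\gamma)$. From now on $\pi\propto e^{-|p|^2/2-U}$, with
\[
U=\sum_jV(q_j)+\eps\sum_{j<l}K(q_j-q_l),\qquad\eps=\beta/N.
\]
Let $a_j=\nabla_{p_j}$ and $\nabla_j=\nabla_{q_j}$. Their adjoints in $L^2(\pi)$ are $a_j^*=p_j-a_j$ and $\nabla_j^*=\nabla_jU-\nabla_j$. Then
\[
\mL=A-\gamma\fn,\qquad A=\sum_j(a_j^*\cdot\nabla_j-\nabla_j^*\cdot a_j),\qquad\fn=\sum_ja_j^*\cdot a_j.
\]
We write $\|\cdot\|$ for the $L^2$ norm and $|f|_\pm=\|(1+\fn)^{\pm1/2}f\|$. Constants $C$, and those implicit in $\lesssim$, are independent of $N$, of $\gamma$, and of the frequency $\omega$ below.

Let $\mS$ be the space of complex polynomials in $p$ whose coefficients are bounded functions of $q$ with weak gradient in $L^2(\pi)$. Lemma \ref{lem:one} below gives $\nabla U\in L^2(\pi)$, so $A\mS\subset L^2(\pi)$. Almost every coordinate line misses the collisions, and integration by parts along such lines shows that $A$ is skew-symmetric on $\mS$. Let $\mW$ be the completion of $\mS$ for the norm $|f|_++|Af|_-$. Hermite expansion in $p$ shows that $C_c^\infty(\X)\subset\mW$.

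Both theorems follow from a hypoelliptic Poincar\'e inequality in the sense of \cite{AAMN}.

\begin{prop}\label{prop:P}
For all $N\geq2$, $\omega\in\R$ and $f\in\mW$ with $\pi f=0$,
\[
\|f\|\lesssim\|af\|+|(A-i\omega)f|_-.
\]
\end{prop}

\section{Resampling one particle: Equilibrium estimates}\label{sec:eq}
\subsection{One particle in a frozen environment}
Let $\mM$ be the set of positive measures on $\R^d$ of mass at most $\beta$. It is compact in the vague topology. For $\nu\in\mM$, let $\Phi_\nu=K*\nu$ if $d\geq3$, and $\Phi_\nu(x)=\int\log\frac{1+|y|}{|x-y|}\,\nu(dy)$ if $d=2$. Define
\[
w_\nu=Z_\nu^{-1}e^{-V-\Phi_\nu},\qquad\sigma_\nu=\sqrt{w_\nu},\qquad F_\nu=|\cdot|^{1-d}*\nu,
\]
where $Z_\nu$ makes $w_\nu$ a probability density. The conditional density of $q_j$ given the other particles is $w_\nu$ with $\nu=\eps\sum_{l\neq j}\delta_{q_l}$. Identifying radial functions with their profiles, we set $K_0=(K-K(1))_+$.

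\begin{lem}\label{lem:one}
(i) We have $w_\nu\lesssim(1+|x|)^\beta e^{-V-K_0*\nu}$. The map $\nu\mapsto\sigma_\nu$ is continuous from $\mM$ to $L^2(\R^d)$, with range bounded in $H^1_{\rm loc}$.

(ii) If $\nu=\eps\sum_l\delta_{y_l}\in\mM$ and $\alpha_l\in\R^d$, then
\[
\int\Big|\sum_l\alpha_l\cdot\eps\nabla K(x-y_l)\Big|^2w_\nu\,dx\lesssim\eps\sum_l|\alpha_l|^2.
\]
(iii) For such $\nu$, and $u\in H^1(\R^d)$ supported in $\{|x|\leq R\}$,
\[
\int\Big(|\nabla\Phi_\nu|^2+\sum_l|\eps\nabla K(x-y_l)|^2\Big)|u|^2w_\nu\,dx\leq C_R\int|\nabla u|^2dx.
\]
\end{lem}

\begin{proof}
(i) Jensen's inequality on the unit ball gives $Z_\nu\gtrsim1$. Also $\Phi_\nu\geq K_0*\nu-\beta\log(1+|x|)$. This proves the bound. The kernel defining $\Phi_\nu$ is a continuous $L^1_{\rm loc}$-valued function of $y$ that vanishes at infinity. So $\nu\mapsto\Phi_\nu$ is continuous into $L^1_{\rm loc}$, and dominated convergence gives the continuity of $\sigma_\nu$. The $H^1_{\rm loc}$ bound follows from (iii) by density.

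(ii) Let $\kappa_l=|x-y_l|^{1-d}\one_{|x-y_l|\leq1/8}$, so that $|\nabla K(x-y_l)|\lesssim1+\kappa_l$. By Schur's test it suffices to show $\eps\sum_l\int\kappa_m\kappa_le^{-K_0*\nu}\lesssim1$ for each $m$. Translate $y_m$ to $0$ and put $\rho_l=|y_l|$. Only $\rho_l\leq1/4$ contributes.

On $\{|x|\leq r\}$ we have $K_0*\nu\geq\phi(r):=\eps\sum_lK_0(r+\rho_l)$, and $\phi$ is nonincreasing. Splitting the integral at $|x|=2\rho_l$ gives
\[
\int\kappa_m\kappa_le^{-K_0*\nu}\lesssim\rho_l^{2-d}e^{-\phi(2\rho_l)}+\int_{2\rho_l}^{3/4}r^{1-d}e^{-\phi}\,dr\lesssim\int_{2\rho_l}^{3/4}r^{1-d}e^{-\phi}\,dr,
\]
the first term being absent if $\rho_l=0$. After multiplying by $\eps$ and summing over $l$, we obtain at most $C\int_0^{3/4}(-\phi')e^{-\phi}\,dr\leq C$.

(iii) Since $\Phi=\Phi_\nu$ is harmonic off the poles, $\Delta e^{-\Phi}=|\nabla\Phi|^2e^{-\Phi}$ in distributions. Testing against $|u|^2$ gives $\int|\nabla\Phi|^2|u|^2e^{-\Phi}\leq4\int|\nabla u|^2e^{-\Phi}$, which bounds the first term.

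In the second term, the poles with $|y_l|>R+1$ contribute a bounded weight. For the others, choose $c_R$ so that $t_l=\eps(K(x-y_l)+c_R)\geq0$ on the ball, and let $\Psi=\sum_l(1-e^{-t_l})$. Then $-\Delta\Psi=\sum_l|\nabla t_l|^2e^{-t_l}$. For each $l$,
\[
w_\nu\leq C_Re^{-\sum_mt_m}\leq C_Re^{-t_l+1-\Psi}\leq C_R'e^{-t_l}/(1+\Psi).
\]
We conclude by the classical inequality $\int\frac{-\Delta\Psi}{1+\Psi}|u|^2\leq\int|\nabla u|^2$.
\end{proof}

\subsection{Correlations and commutators}
Write $z_j=(q_j,p_j)$. In this subsection $N\geq N_0$, with $N_0=N_0(d,\beta,V)$ large.

\begin{lem}\label{lem:corr}
Condition $\pi$ on any set of particles, leaving $n\geq2$ of them free. Any two free particles have maximal correlation $O(\eps)$. With sums over the free particles, and $\Var_j$ the variance given all particles except $j$,
\[
\sum_j\Var\E[f|z_j]\leq2\Var f,\qquad\Var f\lesssim\sum_j\E\Var_jf.
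\]
\end{lem}

\begin{proof}
For two free particles $j,l$, let $T\phi(z_j)=\E[\phi(z_l)|z_j]$ act on centered functions. By exchangeability $T$ is self-adjoint. We claim that
\begin{equation}\label{eq:T}
-C\eps\leq T\leq1/(2N).
\end{equation}
The momenta are independent, so we may ignore them.

If $n=2$, the joint density is proportional to $w(x)w(y)e^{-\eps K(x-y)}$ with $w=w_\nu$. By Lemma \ref{lem:one}(i) and Young's inequality, the kernel $K$ is bounded on $L^2(w)$. The kernel $e^{-\eps K}-1+\eps K$ has norm $o(\eps)$ there, uniformly in $\nu$. Indeed, its $L^1$ norm on the unit ball is $o(\eps)$, and for $|x-y|\geq1$ it is $O(\eps^2(1+|x|)(1+|y|))$.

The marginal density is $uw$, where $\|u-1\|_{L^2(w)}\lesssim\eps$ and, by Jensen's inequality, $u\geq1-C\eps$. A centered $\phi$ therefore has $|\int\phi w|\lesssim\eps\|\phi\|$. Since $K$ is positive definite on measures of total mass zero, we obtain $-C\eps\leq T\leq o(\eps)$. In particular $T\leq1/(3N)$.

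Suppose that $-\mu'\leq T\leq\mu$ whenever $n-1$ particles are free. With $n$ free particles, conditioning on a third one gives
\[
T^2-\mu'(1-T^2)\leq T\leq T^2+\mu(1-T^2).
\]
So the spectrum of $T$ lies in $[-\mu',\mu/(1-\mu)]\cup\{1\}$. The isolated point $1$ is not an eigenvalue, because the joint density is positive almost everywhere. Thus $1/\mu$ decreases by one at each step, and \eqref{eq:T} follows.

Given centered functions $\phi_j$, split them into their average over $j$ and the remainder. Then \eqref{eq:T} gives
\[
\Var\sum_j\phi_j(z_j)\leq(1+\eta_n)\sum_j\|\phi_j\|^2,\qquad\eta_n=\frac{n-1}{2N}+C\eps.
\]
By duality, $\sum_j\Var\E[f|z_j]\leq(1+\eta_n)\Var f$.

Let $C_n$ be the best constant in the last assertion of the lemma, so that $C_1=1$. Summing $\Var f=\E\Var(f|z_j)+\Var\E[f|z_j]$ over $j$ gives $C_n\leq C_{n-1}(1-\frac{\eta_n}{n-1})^{-1}$. Since $\sum_{n=2}^N\eta_n/(n-1)\lesssim1$, the constants $C_n$ are bounded.
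\end{proof}

For $S\subset\{1,\dots,N\}$, let $\pi_S\propto e^{-|p_S|^2/2-U_S}$ be the marginal law of $z_S$. Thus $\nabla_lU_S=\E[\nabla_lU|z_S]$. Define $A_S$ and $\mS_S$ from $U_S$ as before. For $m\in S$, let $\Pi_m$ be the conditional expectation given $z_{S\setminus m}$, and let $D_m=1-\Pi_m$. These projections depend on $S$, which will be clear from the context. They commute with $\fn$.

\begin{lem}\label{lem:comm}
(i) $\Pi_m$ maps $\mS_S$ to $\mS_{S\setminus m}$, and
\[
A_{S\setminus m}\Pi_m=\Pi_mA_S-\Gamma_m,\qquad A_SD_m=D_mA_S+\Gamma_m+\Gamma_m^*.
\]
Here $\Gamma_m=\Pi_m\Gamma_mD_m$ satisfies
\[
|\Gamma_m\phi|_-\lesssim\sqrt\eps\|D_m\phi\|,\quad\|\Gamma_m\phi\|\lesssim\sqrt\eps|D_m\phi|_+,\quad\|\Gamma_m^*\phi\|\lesssim\sqrt\eps\|a\phi\|.
\]
(ii) If $j\neq l$ and $\Pi_{jl}$ is the conditional expectation given $z_{S\setminus\{j,l\}}$, then
\[
\|(\Pi_l\Pi_j-\Pi_{jl})\phi\|\lesssim\eps(\|D_j\phi\|+\|D_l\phi\|).
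\]
\end{lem}

\begin{proof}
(i) Condition on $z_{S\setminus m}$, which leaves $n=N-|S|+1$ free particles. Up to a constant, $G=\sum_{l\in S\setminus m}\alpha_l\cdot\nabla_lU$ is a symmetric sum of one-particle functions of the free particles. Lemmas \ref{lem:corr} and \ref{lem:one}(ii) give
\[
n\Var\E[G|z_m]\leq2\Var G\lesssim n\eps|\alpha|^2.
\]
By duality, $c_l\phi:=\Cov(\phi,\nabla_lU_S|z_{S\setminus m})$ satisfies $\sum_{l\in S\setminus m}\|c_l\phi\|^2\lesssim\eps\|D_m\phi\|^2$.

Differentiating under the integral gives $\nabla_l\Pi_m=\Pi_m\nabla_l-c_l$. The first identity follows, with $\Gamma_m=\sum_{l\in S\setminus m}a_l^*\cdot c_l$. The second follows by skew-symmetry. For the bounds, note that $a$ commutes with the $c_l$, that $|a^*\cdot v|_-\leq\|v\|$, and that $\|a^*\cdot v\|\leq|v|_+$.

(ii) Lemma \ref{lem:corr} gives $\|(\Pi_l\Pi_j-\Pi_{jl})\phi\|\leq C\eps\|\phi-\Pi_{jl}\phi\|$. Also $\|\phi-\Pi_l\Pi_j\phi\|\leq\|D_j\phi\|+\|D_l\phi\|$. These imply the claim once $C\eps\leq1/2$.
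\end{proof}

\subsection{A multiplier identity}
Let $(x,v)$ be the positions and momenta of a chosen group of particles, and let $A'$ be the part of $A$ coming from the other particles. For $g\in\mS$, set $r=(A-i\omega)g$. Let $u,u_1,u_2$ be the Gaussian averages in $v$ of $g$, $vg$ and $(v\otimes v-I)g$. Then
\[
\|g-u\|+|u_1|_++\|u_2\|\lesssim\|ag\|.
\]
The averages of $r$ and $vr$ are, respectively,
\[
(A'-i\omega)u-\nabla_x^*u_1\qquad\text{and}\qquad(A'-i\omega)u_1+\nabla_xu-\nabla_x^*u_2.
\]
Let $\sB$ be an operator from functions to vector fields that acts only on the position variables. Pair these two expressions with $\sB^*u_1$ and $\sB u$. The frequency $\omega$ cancels, and we obtain
\begin{equation}\label{eq:mult}
\begin{aligned}
\la u,\nabla_x^*\sB u\ra={}&\la r,v\cdot\sB u\ra+\la\sB^*u_1,r\ra+\la u_2,\nabla_x\sB u\ra\\
&+\la\nabla_x\sB^*u_1,u_1\ra+\la u_1,[A',\sB]u\ra.
\end{aligned}
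\end{equation}
This is the computation of \cite{DMS}, with a moving environment. The bounds on $\sB$ that justify it are checked in each application.

\section{Dispersal of clusters: The typical particle}\label{sec:typ}
For $j\in B\subset\{1,\dots,N\}$, let $F_j^B=\eps\sum_{l\in B\setminus j}|q_j-q_l|^{1-d}$. We write $k=|B|$. In the next statement all objects, including $N$ and $\omega$, may vary along a sequence, to which $\limsup$ and $o(1)$ refer.

\begin{prop}\label{prop:typ}
Let $h_B\in\mS_B$ be indexed by a family of nonempty sets $B$. Suppose that $(A_B-i\omega)h_B=r_B+E_B$, where
\[
\sum_B\big(k\|h_B\|^2+\|E_B\|^2\big)\lesssim1,\qquad\sum_Bk\big(\|ah_B\|^2+|r_B|_-^2\big)\to0.
\]
Then
\[
\lim_{M\to\infty}\limsup\sum_B\int\#\{j\in B:|q_j|+F_j^B>M\}\,|h_B|^2d\pi_B=0.
\]
\end{prop}

Write $\E_*[G]=\sum_Bk\int G_B|h_B|^2d\pi_B$, and let $\bar G$ be the Gaussian average of $G$ in $p$. Since $\|h_B-\bar h_B\|\leq\|ah_B\|$,
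\begin{equation}\label{eq:maxw}
\E_*[G-\bar G]\to0\quad\text{if }G\text{ is uniformly bounded}.
\end{equation}
Decompose $U_B=\sum_{j\in B}V(q_j)+I+\tilde U$, where $I$ is the interaction energy inside $B$. By Lemma \ref{lem:one}(i), each particle outside $B$ has a bounded conditional density. Hence $|\nabla_j\tilde U|\lesssim1$, and we normalize $\tilde U(0)=0$. Let $I_0$ be $I$ with $K$ replaced by $K_0$.

\subsection{An elliptic estimate in high dimensions}
When $d\geq4$ we first need an a priori bound. Let $\ell=\eps^{1/(d-2)}$ be the distance at which a pair has unit energy.

\begin{lem}\label{lem:high}
Let $d\geq4$ and assume the hypotheses of Proposition \ref{prop:typ}. Its conclusion holds for the sets with $k>\ell^{-2}$. For the other sets,
\[
\lim_{M\to\infty}\limsup\E_*[\one_{k\leq\ell^{-2}}\one_{I>Mk}]=0.
\]
\end{lem}

\begin{proof}
Let $U^\circ=U_B-\tilde U$ and $L=-\Delta+\nabla U^\circ\cdot\nabla$, acting in $L^2(e^{-U^\circ})$ on smooth functions compactly supported away from collisions. Since $\Delta U^\circ\lesssim k$, conjugation by $e^{-U^\circ/2}$ gives the form inequality
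\begin{equation}\label{eq:gs}
\mathsf H:=-\Delta+\tfrac14|\nabla U^\circ|^2\leq L+Ck.
\end{equation}
Put $\Omega_0=k+\ell^{-2}$ and $\Omega=Q\Omega_0$, with $Q$ large. Define $\fm=(\Omega^2+|\nabla^2I|^2)^{1/2}$, using the Hilbert--Schmidt norm.

\emph{Step 1: two properties of $\fm$.} Let $s$ be the smallest distance between particles of $B$. An off-diagonal block of $\nabla^2I$ shows that $\eps s^{-d}\lesssim\fm$. Schur's test and a packing bound give
\begin{equation}\label{eq:slow}
|\nabla\fm|\lesssim\max_j\sum_{l\neq j}\eps|q_j-q_l|^{-d-1}\lesssim\eps s^{-d-1}\lesssim Q^{\frac1d-\frac12}\fm^{3/2}.
\end{equation}
The field $Y=\nabla^2I\,\nabla U^\circ/\fm$ satisfies $|Y|\leq|\nabla U^\circ|$. Since $I$ is harmonic, $\nabla^2V$ is bounded and $Q$ is large,
\[
\dv Y\geq\fm-\Omega-C\sqrt k-|\nabla U^\circ|\sqrt\fm.
\]
Integration by parts gives $\dv Y\leq-\Delta+|Y|^2$ as forms. Hence, uniformly for large $Q$,
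\begin{equation}\label{eq:form}
\fm\lesssim\mathsf H+\Omega\lesssim L+\Omega.
\end{equation}

\emph{Step 2: second derivatives.} For real Lipschitz $\chi$ we have the localization formula
\[
\operatorname{Re}\la\chi^2u,(L+\Omega)u\ra=\la\chi u,(L+\Omega)\chi u\ra-\|u\nabla\chi\|^2.
\]
With $\chi=\sqrt\fm$, \eqref{eq:slow} and \eqref{eq:form} give $\|\fm u\|+\|\sqrt\fm\nabla u\|\lesssim\|(L+\Omega)u\|$. Bochner's identity $\|\nabla^2u\|^2=\|Lu\|^2-\la\nabla u,\nabla^2U^\circ\nabla u\ra$ then gives
\[
\|\nabla^2u\|\lesssim\|(L+\Omega)u\|.
\]

The operator $L$ is essentially self-adjoint. To see this, let $u\in L^2$ solve $(L+\Omega)u=0$ in distributions. Use the localization formula with $\chi=\fm^{-1/2}\zeta(\fm/n)\zeta(|q|/n)$, where $\zeta$ is a cutoff. As $n\to\infty$ we get $\|u\|\lesssim Q^{1/d-1/2}\|u\|$, so $u=0$. Consequently $\sB=\nabla(L+\Omega)^{-1}$ satisfies
\[
\|\sB\|\leq\Omega^{-1/2},\qquad\|\nabla\sB\|\lesssim1,\qquad\|\nabla\sB^*\|\leq1.
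\]

\emph{Step 3: high frequencies are negligible.} Multiplication by a constant multiple of $e^{-\tilde U/2}$ carries $h_B$ isometrically to the system with potential $U^\circ$. It adds $\nabla\tilde U\cdot(a-p/2)h_B$ to $E_B$. This term has norm $O(\sqrt k|h_B|_+)$, so the bounds in the hypotheses are preserved.

Apply \eqref{eq:mult} with $x=q_B$ and $A'=0$. The integrations by parts are justified by the density of test functions in the domain of $L$. Multiplying by $k$ and summing, with $u_B$ the momentum average of the transformed $h_B$, gives
\[
\sum_Bk\la u_B,L(L+\Omega)^{-1}u_B\ra\lesssim Q^{-1/2}+o(1).
\]
The function $\tilde u=\Omega(L+\Omega)^{-1}u$ satisfies $\|u-\tilde u\|^2\leq\la u,L(L+\Omega)^{-1}u\ra$ and $\la\tilde u,L\tilde u\ra\leq\Omega\|u\|^2$. So for functions $0\leq G_B(q)\leq1$,
\begin{equation}\label{eq:princ}
G\leq\eta(1+L/\Omega_0)\text{ as forms}\quad\Longrightarrow\quad\limsup\E_*[G]\lesssim Q^{-1/2}+\eta Q.
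\end{equation}
With $Q=\eta^{-1/2}$, the right side tends to zero with $\eta$.

\emph{Step 4: large sets.} Let $k>\ell^{-2}$. For large $t$, and with the other positions fixed, $\{q_j:F_j^B>t\}$ has volume $O(1/t)$. By Sobolev's inequality its indicator is at most $Ct^{-2/d}(-\Delta_j)$. Outside this set, $|\nabla_jU^\circ|\geq t$ once $|q_j|$ is large enough. Therefore
\[
\frac1k\#\{j:|q_j|+F_j^B>M\}\leq\frac{\eta(M)}k\mathsf H,\qquad\eta(M)\to0.
\]
Now use \eqref{eq:gs}, \eqref{eq:princ} and $\Omega_0\leq2k$.

\emph{Step 5: small sets.} Let $k\leq\ell^{-2}$. Since $(\ell/r)^{d-4}\leq1+\ell^2\eps r^{-d}$,
\[
\frac Ik\lesssim\big(1+\ell^2|\nabla^2I|\big)\cdot\frac{\ell^2}k\sum_{j\neq l}|q_j-q_l|^{-2}.
\]
Both factors are at most $C(1+L/\Omega_0)$ as forms. For the first this is \eqref{eq:form}. For the second it is Hardy's inequality in $q_l$. Apply \eqref{eq:princ} to the indicator that either factor is large.
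\end{proof}

\subsection{Proof of Proposition \ref{prop:typ}}
By Lemma \ref{lem:high}, when $d\geq4$ we may discard the sets with $k>\ell^{-2}$.

\emph{Step 1: a virial inequality.} For a suitable constant $C_0$,
\[
\fe:=C_0+\frac{|p|^2/2+U_B}k\asymp1+\frac{|p|^2+\sum_jV(q_j)+I_0}k.
\]
Fix $T\geq1$. Put $\varphi=T/(T+\fe)$ and $X_T=\E_*[\varphi\fe]$. Note that $A_B\varphi=0$ and $\varphi\fe\asymp\min(\fe,T)$.

Let $b(q)$ be a real vector field with $|b_j|\leq1+|q_j|$ and $\nabla b\in L^1(\pi_B)$, and let $\Theta=\varphi\,p\cdot b$. Then $|\Theta|+|a\Theta|\lesssim Tk$, so $\sum_B\la r_B,\Theta h_B\ra\to0$. For a unit vector $e$ we have the Gaussian inequality
\begin{equation}\label{eq:gauss}
\|(p\cdot e)g\|^2\leq2\|g\|^2+4\|e\cdot ag\|^2.
\end{equation}
Apply it for fixed $q$ to $g=\varphi h_B$, using $|a\varphi|\lesssim\varphi$ and $|b|^2\lesssim k\fe$. This gives $\sum_B\|\Theta h_B\|^2\lesssim X_T+o(1)$. Since
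\[
\int(A_B\Theta)|h_B|^2d\pi_B=-2\operatorname{Re}\la r_B+E_B,\Theta h_B\ra,
\]
we obtain, with a constant independent of $T$,
\begin{equation}\label{eq:vir}
\E_*\Big[\frac\varphi k\big(p\cdot(\nabla b)p-b\cdot\nabla U_B\big)\Big]\lesssim X_T^{1/2}+o(1).
\end{equation}
Inequality \eqref{eq:gauss} also gives $\E_*[|p|^2/k]\lesssim1$. Take $b=-q$, and use Assumptions \ref{ass}(i) and $-q\cdot\nabla I\lesssim I_0+k$. The result is
\begin{equation}\label{eq:X}
X_T\lesssim1+\E_*[\varphi I_0/k]+o(1).
\end{equation}

\emph{Step 2: convex multipliers.} Let $\psi$ be convex and invariant under permutations of the particles, with $|\nabla_j\psi|\leq1$ and $\nabla^2\psi\in L^1(\pi_B)$. Monotonicity of $\nabla\psi$ between $q$ and the configuration with $q_j,q_l$ exchanged gives
\[
(\nabla_j\psi-\nabla_l\psi)\cdot(q_j-q_l)\geq0.
\]
The force is repulsive, so $-\nabla\psi\cdot\nabla I\geq0$. Hence \eqref{eq:vir} with $b=\nabla\psi$ gives, for every $\eta>0$,
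\[
\E_*[\varphi\,p\cdot\nabla^2\psi\,p/k]\leq\eta X_T+C_\eta+o(1).
\]
For fixed $q$, the Paley--Zygmund and Markov inequalities show that
\[
\{p\cdot\nabla^2\psi\,p\geq\Delta\psi/2,\ |p|^2\leq Ck\}
\]
has Gaussian probability bounded below. On this set $\varphi\gtrsim\varphi(q,0)=\max_p\varphi$. We apply \eqref{eq:maxw} to $\min(\varphi\,p\cdot\nabla^2\psi\,p/k,T)$ and rename $\eta$:
\begin{equation}\label{eq:conv}
\E_*[\min(\varphi\Delta\psi/k,T)]\leq\eta X_T+C_\eta+o(1).
\end{equation}

\emph{Step 3: the energy.} We claim that
\begin{equation}\label{eq:en}
\lim_{T\to\infty}\limsup X_T/T=0.
\end{equation}
If $d\leq3$, take $\psi=k^{-1}\sum_{j<l}|q_j-q_l|$. This is the function whose gradient appears in the corrector of \cite{LM}. Since $K_0(r)\leq1/r$, we have $\Delta\psi\gtrsim I_0$. Also $\varphi I_0/k\lesssim T$. So \eqref{eq:X} and \eqref{eq:conv} give $\limsup X_T\lesssim1$.

If $d\geq4$, insert $\varphi I_0/k\leq\sqrt T+CT\one_{I>\sqrt Tk}$ in \eqref{eq:X} and use Lemma \ref{lem:high}.

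\emph{Step 4: clusters.} Fix $\eta>0$ and consider the compact symmetric set
\[
\mathcal K=\big\{q\in\R^{dk}:|q|^2\leq CTk,\ \#\{j:F_j^B\geq M\}\geq\eta k\big\},
\]
where $C$ is such that $\fe\leq T$ implies the first condition. Split $F_j^B$ into the sums over $l<j$ and $l>j$. For independent standard Gaussian positions, the first sum is at least $M/2$ with probability $O(1/M)$, conditionally on $q_1,\dots,q_{j-1}$. The same holds for the second sum in the reverse order. Thus, for large $M$,
\[
|\mathcal K|\leq e^{CTk}(C/M)^{\eta k/2}.
\]

Choose a bounded open set $O\supset\mathcal K$ whose volume is at most twice this bound. By Brenier's theorem, there is a convex $\psi_0$ with $|\nabla_j\psi_0|\leq1$ whose gradient carries the uniform law on $O$ to the uniform law on a product of $k$ unit balls. Its Alexandrov Hessian has determinant equal to the ratio of these volumes almost everywhere on $O$ \cite{M}. By the arithmetic-geometric mean inequality, $\Delta\psi_0\gtrsim k|O|^{-1/(dk)}$ on $O$ in distributions.

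Mollify $\psi_0$ and average over permutations. If $M$ is large in terms of $T$ and $\eta$, the result is admissible in Step 2 and satisfies $\Delta\psi\geq2Tk$ on $\mathcal K$, for every $k$. By \eqref{eq:conv},
\[
\E_*[\one_{\mathcal K}\one_{\fe\leq T}]+\E_*[\one_{\fe>T}]\lesssim(1+X_T)/T+o(1).
\]
On the remaining set, the fraction of particles with $|q_j|+F_j^B>2M$ is at most $\eta+CT/M^2$. Let $M\to\infty$, then $T\to\infty$ using \eqref{eq:en}, and then $\eta\to0$.\qed

\section{Dispersal of clusters: The particles out of equilibrium}\label{sec:tag}
Let $N\geq N_0$. In the full system define
\[
\mN=\sum_jD_j,\qquad[f]=\|\mN^{1/2}f\|,\qquad[f]_-=|\mN^{1/2}f|_-.
\]
Informally, $\mN$ counts the particles that are out of equilibrium. Lemma \ref{lem:corr} gives $\|f-\pi f\|\lesssim[f]$. Since $a_jf=a_jD_jf$, we also have $\|af\|\leq[\fn^{1/2}f]$.

\subsection{Removing the particles in equilibrium}
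We process the particles in the order $1,\dots,N$, starting from $\phi_\emptyset=f$. Before step $m$ we hold a family $(\phi_B)$ indexed by $B\subset\{1,\dots,m-1\}$, with $\phi_B\in L^2(\pi_{B\cup\{m,\dots,N\}})$. Step $m$ replaces $\phi_B$ by two functions: $\Pi_m\phi_B$, with label $B$, and $D_m\phi_B$, with label $B\cup\{m\}$.

Each step is an isometry commuting with $\fn$. So is their composition
\[
J:L^2(\pi)\to\bigoplus_BL^2(\pi_B).
\]
Let $J^j$ be the isometry obtained when step $j$ only adds $j$ to the label and leaves the function unchanged.

\begin{lem}\label{lem:J}
With $d_j=\|D_jf\|$,
\[
\|\one_{j\in B}Jf-J^jD_jf\|\lesssim\eps\Big(jd_j+\sum_{l<j}d_l\Big).
\]
Moreover $\sum_Bk\|(Jf)_B\|^2\lesssim[f]^2$ and $\sum_Bk\|(J^jf)_B\|^2\lesssim\|f\|^2+[f]^2$.
\end{lem}

\begin{proof}
Let $e_l=\|\one_{l\in B}Jf\|$. For $0\leq m<j$, define $\chi_m$ by performing steps $1,\dots,m$, then applying $D_j$, and then performing the remaining steps of $J^j$. Thus $\chi_0=J^jD_jf$ and $\chi_{j-1}=\one_{j\in B}Jf$.

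Exchanging $D_j$ with step $m$ changes the two outputs by $\Pi_m\Pi_j-\Pi_{jm}$ and $\Pi_j\Pi_m-\Pi_m\Pi_j$. By Lemma \ref{lem:comm}(ii),
\[
\|\chi_m-\chi_{m-1}\|\lesssim\eps(\|\chi_{m-1}\|+e_m).
\]
Since $\eps N=\beta$, Gronwall's lemma gives $e_j\leq\max_m\|\chi_m\|\lesssim d_j+\eps\sum_{l<j}e_l$. A second application gives $\sum_{l<j}e_l\lesssim\sum_{l<j}d_l$. The first claim follows, and so does $\sum_je_j^2\lesssim\sum_jd_j^2$. The last claim is the same argument with $j$ omitted from the order.
\end{proof}

\subsection{Tightness}
Call a sequence $(N,\omega,f)$, with $N\to\infty$ and $f\in\mS$, \emph{slow} if
\begin{equation}\label{eq:slowseq}
[f]=1,\qquad[\fn^{1/2}f]+[(A-i\omega)f]_-+\|af\|\,\|\mN f\|\to0.
\end{equation}
Write $g_j=D_jf$ and $F_j=F_j^{\{1,\dots,N\}}$. Note that $\sum_j\|g_j\|^2=1$.

\begin{prop}\label{prop:tag}
Every slow sequence satisfies
\[
\lim_{M\to\infty}\limsup\sum_j\int\one_{|q_j|+F_j>M}|g_j|^2d\pi=0.
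\]
\end{prop}

\begin{proof}
\emph{Step 1: the equation for $Jf$.} Let $h=Jf$ and $r=J(A-i\omega)f$. Applying Lemma \ref{lem:comm}(i) at every step gives
\[
(A_B-i\omega)h_B=r_B+E'_B+\sum_{m\in B}E_B^m.
\]
Here $E'$ collects the terms $\Gamma_m$, and $E^m$ is the term $\Gamma_m^*$. The latter occurs only in the output whose label contains $m$. By Lemma \ref{lem:J},
\[
\|E'\|\lesssim\sqrt\eps\sum_m|\one_{m\in B}h|_+\lesssim[(1+\fn)^{1/2}f]\lesssim1,\qquad\sum_m\|E^m\|^2\lesssim\|af\|^2.
\]
Restrict to $1\leq k\leq n:=\|af\|^{-2}$. By Cauchy--Schwarz, the total error is then bounded in $L^2$. Lemma \ref{lem:J} and \eqref{eq:slowseq} give the other hypotheses of Proposition \ref{prop:typ}. Its conclusion therefore holds for this family, whatever the order of the particles.

\emph{Step 2: moving $j$ to the front.} Lemma \ref{lem:comm}(ii) gives
\[
\|D_lD_jf\|^2=\la D_lf,D_jf\ra+O\big(\eps d_j(d_j+d_l)\big).
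\]
Thus $\sum_j[g_j]^2\lesssim1+\|\mN f\|^2$. By Lemma \ref{lem:J},
\[
\sum_j\|\one_{k>n}J^jg_j\|^2\lesssim\|af\|^2(1+\|\mN f\|^2)\to0.
\]
Fix $t>0$ and split the particles into $\lceil1/t\rceil$ blocks of size at most $tN+1$. For each block, use an order that begins with it. Lemma \ref{lem:J} gives
\[
\sum_{j\in\text{block}}\|\one_{j\in B}Jf-J^jg_j\|^2\lesssim t^2\sum_{j\in\text{block}}d_j^2.
\]
Sum over the finitely many blocks and use Step 1. This yields
\begin{equation}\label{eq:front}
\lim_{M\to\infty}\limsup\sum_j\sum_B\int\one_{|q_j|+F_j^B>M}|(J^jg_j)_B|^2d\pi_B\lesssim t^2.
\end{equation}

\emph{Step 3: restoring the removed particles.} Fix $j$ and put
\[
\alpha_l=\min\big(\tfrac12,\eps M^{-2}|q_j-q_l|^{1-d}\big).
\]
Conditional densities are bounded, so $\Pi_l\alpha_l\lesssim\eps M^{-2}$ in every subsystem. Since $|\phi|^2\leq2|\Pi_l\phi|^2+2|D_l\phi|^2$,
\[
\Pi_l\big[(1-\alpha_l)|\phi|^2\big]\geq(1-C\eps M^{-2})|\Pi_l\phi|^2+\Pi_l\big[(1-2\alpha_l)|D_l\phi|^2\big].
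\]
This may be multiplied by any nonnegative weight independent of $z_l$. Applying it at each step of $J^j$ gives
\begin{multline*}
\int\one_{|q_j|\leq M}\prod_{l\neq j}(1-\alpha_l)|g_j|^2d\pi\\
\geq(1-CM^{-2})\sum_B\int\one_{|q_j|\leq M}\prod_{l\in B\setminus j}(1-2\alpha_l)|(J^jg_j)_B|^2d\pi_B.
\end{multline*}
The product on the right is at least $1-2/M$ where $F_j^B\leq M$. The product on the left is at most $e^{-1/2}$ where $F_j\geq M^2$. Sum over $j$, use \eqref{eq:front}, and let $M\to\infty$ and then $t\to0$.
\end{proof}

\section{Proof of main results}\label{sec:proof}
\subsection{A weighted inequality}
\begin{prop}\label{prop:W}
After increasing $N_0$, for all $N\geq N_0$, $\omega\in\R$ and $f\in\mW$,
\[
[f]^2\lesssim[\fn^{1/2}f]^2+[(A-i\omega)f]_-^2+\|af\|\,\|\mN f\|.
\]
\end{prop}

\begin{proof}
Otherwise, by density of $\mS$, there is a slow sequence. Lemma \ref{lem:comm}(i) gives
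\begin{equation}\label{eq:gj}
\sum_j\big(\|ag_j\|^2+|(A-i\omega)g_j|_-^2\big)\lesssim o(1)+\eps+\|af\|^2\to0.
\end{equation}
Take $(x,v)=(q_j,p_j)$, and let $Z$ denote all other variables. Let $u^j$ be the average of $g_j$ in $v$, and let $\nu=\eps\sum_{l\neq j}\delta_{q_l}$.

Choose $(j,Z)$ at random, with law proportional to $\|\sigma_\nu u^j(\cdot,Z)\|_{L^2(\R^d)}^2\,\pi(dZ)$. The total mass of this weight tends to one. Let $\xi$ be $\sigma_\nu u^j(\cdot,Z)$ normalized in $L^2(\R^d)$. Since $\Pi_jg_j=0$, we have $\la\xi,\sigma_\nu\ra=0$. Proposition \ref{prop:tag} gives
\begin{equation}\label{eq:tight}
\lim_{M\to\infty}\limsup\E\|\one_{|x|+F_\nu>M}\,\xi\|^2=0.
\end{equation}

\emph{Step 1: admissible multipliers.} Let $\vartheta(\nu)$ be a smooth function of finitely many integrals $\nu(\phi_i)$, with $\phi_i\in C_c^\infty$. Let $\sB_0$ be a fixed operator that preserves boundedness of functions, and such that $\sB_0$ and $\sB_0^*$ are bounded from $L^2(\R^d)$ to $H_0^1$ of a ball. Set $\sB u=\vartheta\sB_0(w_\nu u)$. Its adjoint in $L^2(\pi)$ has the same form, with $\sB_0^*$ in place of $\sB_0$. Since $w_\nu\lesssim1$, the operators $\sB$, $\nabla_x\sB$ and $\nabla_x\sB^*$ are uniformly bounded.

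For $l\neq j$,
\[
[\nabla_l,\sB]u=(\nabla_l\vartheta)\sB_0(w_\nu u)-\vartheta\sB_0\big(w_\nu u\,D_j[\eps\nabla K(q_l-x)]\big).
\]
Both $\nabla_l\vartheta$ and $\Pi_j[\eps\nabla K(q_l-x)]$ are $O(\eps)$. For the singular part, pair with functions $y_l$. Then apply Cauchy--Schwarz in $l$, and Lemma \ref{lem:one}(iii) to each $\sB_0^*(w_\nu y_l)$. This gives $\sum_{l\neq j}\|[\nabla_l,\sB]u\|^2\lesssim\|u\|^2$, and the same holds for $\sB^*$. Consequently
\[
|\la u_1,[A',\sB]u\ra|\lesssim|u_1|_+|u|_+.
\]
By \eqref{eq:gj}, the right side of \eqref{eq:mult} for $g=g_j$, summed over $j$, tends to zero. With $\mathsf D_\nu b=-\sigma_\nu\dv b-2b\cdot\nabla\sigma_\nu$, this says that
\begin{equation}\label{eq:weak}
\E\big[\vartheta(\nu)\la\xi,\mathsf D_\nu\sB_0(\sigma_\nu\xi)\ra\big]\to0.
\end{equation}

\emph{Step 2: compactness.} Let $\zeta\in C_c^\infty(\R^d)$ be real, and let $G=(\Lambda^2-\Delta)^{-1}$ with $\Lambda\geq1$. Take $\vartheta=1$ and $\sB_0=\zeta\nabla G\zeta$. With $\varrho=\zeta\sigma_\nu\xi$, the inner product in \eqref{eq:weak} equals
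\[
\la\varrho,-\Delta G\varrho\ra-\la\xi,(\sigma_\nu\nabla\zeta+2\zeta\nabla\sigma_\nu)\cdot\nabla G\varrho\ra.
\]
The second term is at most $C_\zeta(M/\Lambda+\|\one_{F_\nu>M}\xi\|)$ for $M\geq1$. On $\{F_\nu\leq M\}$ this follows from $\|\nabla G\|\leq1/\Lambda$. On the complement it follows from Lemma \ref{lem:one}(iii) and $\|\nabla G\|_{L^2\to H^1}\lesssim1$. So \eqref{eq:tight} gives
\[
\lim_{\Lambda\to\infty}\limsup\E\la\varrho,-\Delta G\varrho\ra=0.
\]
As $\varrho$ has bounded norm and support, its laws are tight in $L^2(\R^d)$.

On $\{|x|+F_\nu\leq M\}$ we have $\sigma_\nu\geq c_M>0$. By \eqref{eq:tight}, $\xi$ is therefore approximated in mean square by $\varrho\sigma_\nu/(\sigma_\nu^2+\eta)$, when $0\leq\zeta\leq1$ equals one on a large ball and $\eta$ is small. This expression is a continuous function of $(\nu,\varrho)\in\mM\times L^2$. Hence the laws of $\xi$ are tight as well.

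\emph{Step 3: the limit.} Let $(\nu,\xi)$ now denote a subsequential limit in law. Then $\|\xi\|=1$ and $\la\xi,\sigma_\nu\ra=0$ almost surely. Use \eqref{eq:weak} with $\sB_0=b\la\psi,\cdot\ra$, where $b$ and $\psi$ are real, smooth and compactly supported. By Lemma \ref{lem:one}(i), the map $\nu\mapsto\mathsf D_\nu b$ is bounded and weakly continuous in $L^2$. We can thus pass to the limit. Since $\vartheta$ is arbitrary,
\[
\E\big[\la\xi,\mathsf D_\nu b\ra\la\psi\sigma_\nu,\xi\ra\,\big|\,\nu\big]=0.
\]
For a suitable countable family of $\psi$, the functions $\psi\sigma_\nu$ are dense in real $L^2$ for every $\nu$. Letting them approach $\mathsf D_\nu b$, we find that almost surely $\la\xi,\mathsf D_\nu b\ra=0$ for all $b$.

This means that $\varrho=\sigma_\nu\xi$ belongs to $W^{1,1}_{\rm loc}$ and solves $\nabla\varrho=-\varrho\nabla(V+\Phi_\nu)$. On almost every coordinate line, $\varrho$ and $\Phi_\nu$ are locally absolutely continuous, so $\varrho e^{V+\Phi_\nu}$ is constant along the line. Hence $\xi$ is a multiple of $\sigma_\nu$. This contradicts $\|\xi\|=1$ and $\la\xi,\sigma_\nu\ra=0$.
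\end{proof}

\subsection{Proof of Proposition \ref{prop:P}}
Let $\pi f=0$ and $\|f\|=1$, and suppose that $\delta:=\|af\|+|(A-i\omega)f|_-\leq1$. We must bound $\delta$ from below.

First let $N\geq N_0$. With $\Gamma=\sum_j\Gamma_j$, Lemma \ref{lem:comm}(i) gives
\[
[A,\mN]=\Gamma+\Gamma^*,\qquad|\Gamma\phi|_-\lesssim[\phi],\qquad|\la\Gamma^*\phi,\psi\ra|\lesssim\|a\phi\|\,[\psi].
\]
Let $R_s=s(s+\mN)^{-1}$. It preserves $\mW$, as one sees by expanding it in powers of $(N-\mN)/(N+s)$. From $[A,R_s]=-s^{-1}R_s[A,\mN]R_s$ we get
\begin{equation}\label{eq:R}
\big[[A,R_s]\phi\big]_-\lesssim s^{-1/2}[R_s\phi]+\|a\phi\|\lesssim|\phi|_+.
\end{equation}

Apply Proposition \ref{prop:W} to $R_{s_0}f$. If $s_0$ is large, the term $s_0^{-1}[R_{s_0}f]^2$ coming from \eqref{eq:R} is absorbed on the left. Using Lemma \ref{lem:corr}, we obtain
\[
\|\one_{\mN\leq s_0}f\|^2\leq4\|R_{s_0}f\|^2\lesssim[R_{s_0}f]^2\lesssim s_0\delta.
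\]

Next apply Proposition \ref{prop:W} to $f_s=(R_s^2-R_s^3)f$, and integrate against $ds/s^2$ over $s\geq s_0$. We have $f_s=m(\mN/s)f$ with $m(t)=t/(1+t)^3$, and $\int_0^\infty t^im(t)^2\,dt/t<\infty$ for $i=0,1,2$. By the spectral theorem, the left side dominates $\|\one_{\mN\geq s_0}f\|^2$. By \eqref{eq:R}, the commutators contribute $O(1/s_0)$. The other terms contribute $O(\delta)$, where we use Cauchy--Schwarz in $s$ for the last one.

Adding the two estimates gives $1\lesssim s_0\delta+1/s_0$. Fixing $s_0$ large gives $\delta\gtrsim1$.

It remains to treat each fixed $N<N_0$. Suppose that $\delta\to0$ along a sequence in $\mS$. Proposition \ref{prop:typ}, with the single set $B=\{1,\dots,N\}$, shows that the position marginals of $|f|^2\pi$ are tight in $\mD$. Repeat the proof of Proposition \ref{prop:W} with $x=q$, no environment, and test functions supported in $\mD$. The density is smooth and positive there, so no Hardy inequality is needed. A subsequence of the momentum averages converges in $L^2$ to a function with zero gradient, norm one and mean zero. This is impossible because $\mD$ is connected.\qed

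\subsection{Proof of Theorem \ref{thm:L2}}
A standard argument shows that $C_c^\infty(\X)$ is a core for $\mL$. Indeed, let $u\in L^2(\pi)$ be orthogonal to $(1-\mL)C_c^\infty(\X)$. It is smooth by H\"ormander's theorem. A cutoff $\chi_n=\chi(H/n)$ commutes with $A$, so
\[
\|\chi_nu\|^2+\gamma\|a(\chi_nu)\|^2=\gamma\|u\,a\chi_n\|^2\to0.
\]
Hence $u=0$. In particular, the domain of $\mL$ is contained in $\mW$.

Let $f$ be in this domain, with $\pi f=0$ and $\|f\|=1$. Put $\mu=\|(\mL-i\omega)f\|$. Then $\gamma\|af\|^2\leq\mu$ and $|(A-i\omega)f|_-\leq\mu+\gamma\|af\|$. Proposition \ref{prop:P} gives
\[
1\lesssim(1+\gamma)\sqrt{\mu/\gamma}+\mu,
\]
so $\mu\geq c\min(\gamma,\gamma^{-1})$.

Wei \cite[Theorem 1.3]{We} proved the following. If the generator of a contraction semigroup on a Hilbert space satisfies $\|(\mL-i\omega)f\|\geq\lambda\|f\|$ for all real $\omega$ and all $f$ in its domain, then $\|e^{t\mL}\|\leq e^{\pi/2-\lambda t}$. The numerical constant $e^{\pi/2}$ is less than $5$. We apply this to the functions of mean zero. Undoing the rescaling changes only $c$.\qed

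\subsection{Proof of Theorem \ref{thm:TV}}
Constants may now depend on $N$, $\gamma$ and $W$. For every $\alpha>0$ we have $\mL W\leq-\alpha W+C_\alpha$. It\^o's formula gives $P_tW\leq e^{-\alpha t}W+C_\alpha/\alpha$, and hence $\pi W<\infty$.

For a compact set $\mathcal C\subset\X$, write $P=P_1=Q+E$ with $Q=\one_{\mathcal C}P$. The operator norm of $E$ for $|\cdot|_W$ tends to zero as $\mathcal C$ exhausts $\X$. Choose $\mathcal C$ so that $\|E\|\leq e^{-\lambda}/2$ and $\|EP+QE\|\leq e^{-2\lambda}/2$.

Let $|\varphi|_W\leq1$ and $\pi\varphi=0$. Then $\|QE^m\varphi\|_{L^2}\lesssim2^{-m}e^{-\lambda m}$. Subtract the means in
\[
P^n\varphi=E^n\varphi+\sum_{m<n}P^{n-1-m}QE^m\varphi
\]
and apply Theorem \ref{thm:L2}. This gives $\|\one_{\mathcal C}P^n\varphi\|_{L^2}\lesssim e^{-\lambda n}$.

The transition density is continuous, so $\one_{\mathcal C}P\one_{\mathcal C}$ maps $L^2(\pi)$ boundedly into the bounded functions. Since $P^2=EP+QE+Q^2$,
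\[
|P^{n+2}\varphi|_W\leq\tfrac12e^{-2\lambda}|P^n\varphi|_W+Ce^{-\lambda n}.
\]
Thus $|P_t\varphi|_W\lesssim e^{-\lambda t}$, first for integer times and then for all times. Integrating $P_t\varphi$ against $\nu-\pi$ proves the theorem.\qed

\section{Outlook}\label{sec:out}
For $d=2,3$ our results cover every smooth confinement allowed in \cite{LM}. For $d\geq4$ we fall short of this, since Lemma \ref{lem:high} needs a bounded Hessian. That lemma is the only place where Assumptions \ref{ass}(ii) is used. The constant $c$ comes from a compactness argument, so we have no estimate of its dependence on $\beta$. In particular, the random matrix regime, where $\beta$ grows like $N$, is not covered.

\end{document}
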